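# Sharp asymptotics of the averaged Green's function in a massless environment, and the Bourgain–Spencer conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conlon and Fahim showed that, for coefficients driven by a massless field on $\mathbb Z^d$, the averaged Green's function agrees with the homogenized one up to a relative error $|x|^{-\alpha}$, for some unspecified $\alpha>0$. We determine the optimal error at arbitrary ellipticity contrast. It is $|x|^{-1}$ for $d=3$, $|x|^{-2}\log|x|$ for $d=4$, and $|x|^{-2}$ for $d\ge5$. The proof rests on a non-perturbative decay estimate for the self-energy. For i.i.d. coefficients in $d\ge3$ the same method gives the decay $|x|^{-3d}\log^C|x|$, which proves the Bourgain–Spencer conjecture in its original lattice setting.

## 1. Introduction

### 1.1 Setting

Let $d\ge3$, $\langle x\rangle=1+|x|$ and $\nabla_iu(x)=u(x+e_i)-u(x)$. Let $a(x)$, $x\in\mathbb Z^d$, be a stationary field of symmetric matrices with $\lambda\le a\le1$. The constant $\lambda>0$ is arbitrary, and $a$ need not be diagonal. For $0<\eta\le1$ put
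$$L=\nabla^*a\nabla,\quad G_\eta=(\eta+L)^{-1},\quad \bar G_\eta=\mathbb EG_\eta,\quad g_\eta=(\eta+\nabla^*a_{\rm hom}\nabla)^{-1}.$$
Here $e\cdot a_{\rm hom}e=\inf\mathbb E[(e+\nabla\chi)\cdot a(e+\nabla\chi)]$, the infimum being over stationary square-integrable $\chi$. We identify operators with their kernels. We consider two environments.

**(M)** The massless environment of [CF]. Here $a(x)=\tilde a(\phi(x))$, where $\tilde a$ is $C^1$ with bounded derivative. The law of $\phi$ is a weak limit, as $N\to\infty$ and then $m\to0$, of the measures proportional to
$$e^{-H}d\phi,\qquad H=\sum_{x\in(\mathbb Z/N\mathbb Z)^d}\Big(V(\nabla\phi(x))+\tfrac12m^2\phi(x)^2\Big).$$
The potential $V\in C^2(\mathbb R^d)$ has Hessian bounded above and below by positive constants.

**(I)** The matrices $a(x)$ are i.i.d.

With $P^\perp=1-\mathbb E$, the *self-energy* is the convolution operator
$$K_\eta=\mathbb Ea-\mathbb E\big[a\nabla(\eta+P^\perp LP^\perp)^{-1}P^\perp\nabla^*a\big].\tag{1.1}$$
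It satisfies $\bar G_\eta=(\eta+\nabla^*K_\eta\nabla)^{-1}$, a representation going back to Conlon and Naddaf [CN].

### 1.2 Known results

The main theorem of Conlon and Fahim [CF], which builds on Conlon and Spencer [CS], states that under (M), for some $\alpha>0$,
$$|\nabla^n(\bar G_\eta-G_{{\rm hom},\eta})(x)|\le C\langle x\rangle^{2-d-n-\alpha}e^{-\gamma\sqrt\eta|x|},\qquad n=0,1,2.\tag{1.2}$$
Here $G_{{\rm hom},\eta}$ is the continuum homogenized Green's function. The theorem also gives a mean-square homogenization error $O(\varepsilon^\alpha)$. The strongest later results I know of are the following.

* Conlon and Dabkowski [CD] point out that the argument of [CS] for $n=2$ needs a positivity-preserving semigroup. They remove this assumption under (I) and for functions of $\nabla\phi$, again with an unspecified $\alpha>0$, by proving $|K_\eta(x)|\lesssim\langle x\rangle^{-d-\delta}$ for some $\delta>0$. For general stationary fields they record the decay $\langle x\rangle^{-d+\epsilon}$.
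* For Gaussian fields on $\mathbb R^d$ with covariance $|x|^{2-d}$, Gloria, Neukamm and Otto [GNO] prove optimal corrector and two-scale estimates. Combined with Bella, Giunti and Otto [BGO], these give an expansion of the quenched $\nabla\nabla G$ with relative error $|x|^{-\alpha}\log|x|$. The exponent is $\alpha=\frac12$ for $d=3$ and any $\alpha<1$ for $d\ge4$.
* At *small contrast*, Bourgain [B] and Kim and Lemm [KiL] prove $|K(x)|\lesssim\langle x\rangle^{-3d+\epsilon}$ under (I). Keller and Lemm [KeL] deduce expansions of $\bar G$. Duerinckx, Lemm and Pagano [DLP] extend the method to correlated Gaussian fields, still at small contrast.
* The *Bourgain–Spencer conjecture* [DGL, DLP] asserts that the resulting $C^{2d-\epsilon}$ regularity of $\hat K$ holds at every contrast. The best non-perturbative result, due to Duerinckx [D], is a weak form of $C^{d-\epsilon}$ regularity at the origin, for Gaussian fields with integrable correlations.

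### 1.3 New results

Let
$$\mu(r)=r\quad(d=3),\qquad\mu(r)=\log 2r\quad(d=4),\qquad\mu(r)=1\quad(d\ge5).$$

**Theorem 1.** *Assume (M).*

*(a) For $n=0,1,2$, all $x\in\mathbb Z^d$ and all $0<\eta\le1$,*
$$|\nabla^n(\bar G_\eta-g_\eta)(x)|\le C\,\mu(\langle x\rangle)\,\langle x\rangle^{-d-n}e^{-\gamma\sqrt\eta|x|}.\tag{1.3}$$
*For each $n\ge3$ the same bound holds after adding $C\langle x\rangle^{2-2d}e^{-\gamma\sqrt\eta|x|}$. For $|x|>n$ one may replace $g_\eta$ by the restriction of $G_{{\rm hom},\eta}$ to the lattice.*

*(b) Suppose $\tilde a'(t)$ is positive definite for all $t$. Then, for each $n=0,1,2$ and any $C,\gamma>0$, the estimate (1.3) is false if $\mu$ is replaced by a function that is $o(\mu)$.*

*(c) Fix $0<\eta\le 1$ and $f\in C_c^\infty(\mathbb R^d)$. Let $u_\varepsilon=\varepsilon^2G_{\varepsilon^2\eta}f(\varepsilon\,\cdot)$ and $u_{\rm hom}=G_{{\rm hom},\eta}*f$. Then for $0<\varepsilon\le1$,*
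$$\sup_x\mathbb E|u_\varepsilon(x)-u_{\rm hom}(\varepsilon x)|^2\le C_{f,\eta}\,\varepsilon^2\mu(1/\varepsilon).$$

Thus (1.2) holds with $\alpha=1$ for $d=3$ and $\alpha=2$ for $d\ge4$, with one logarithm when $d=4$. The relative error $\mu(|x|)/|x|^2$ is the square of the first-order two-scale error. Part (c) is the rate of [GNO], here obtained pointwise and for non-Gaussian massless fields.

**Theorem 2.** *For all $x\in\mathbb Z^d$ and $0<\eta\le1$,*
$$|K_\eta(x)|\le Ce^{-\gamma\sqrt\eta|x|}\times\begin{cases}\langle x\rangle^{-d}&\text{(a) for every stationary field,}\\ \langle x\rangle^{2-2d}&\text{(b) under (M),}\\ \langle x\rangle^{-3d}\log^C(2\langle x\rangle)&\text{(c) under (I).}\end{cases}$$

The bounded operators $K_\eta$ decrease as $\eta\downarrow0$, so these bounds pass to the limit $K$. Under (I), therefore, $\hat K\in C^{2d-\epsilon}$ for every $\epsilon>0$ and every $\lambda>0$. This is the Bourgain–Spencer conjecture for i.i.d. coefficients on $\mathbb Z^d$, $d\ge3$. No lower bounds are claimed in Theorem 1(c) or Theorem 2.

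### 1.4 Method

We add to $L$ an infrared regulator that sees only block averages, and remove it one scale at a time. Each increment of $K$ is then exactly a covariance of homogenization commutators.

This identity is a discrete analogue of Wetterich's flow equation [W]. The commutator is a variant of that of [DGO], with $K$ in place of $a_{\rm hom}$. Section 4 adapts the large-scale regularity method of [AL, AS] to obtain Green's function bounds of the type in [MO]. No result of [CF] or [CS] on Green's functions is used.

### 1.5 Conventions

Constants depend only on $d$, $\lambda$, the bounds on $V''$ and $\tilde a'$, and the exponents in the formula at hand. The lower bounds in §6.4 may also depend on $\tilde a$. The constant $\gamma>0$ may decrease from line to line, finitely many times. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm and $\|\cdot\|$ for the $\ell^2$ norm.

At a scale $r\ge1$ put
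$$w(x)=w_r(x)=e^{-\gamma|x|/r},\qquad k_b(x)=\langle x\rangle^{b-d}w(x).$$
Call a kernel $\nu$ *tame* if $|\nu|\lesssim k_0$ and $\sum|\nu|/w\lesssim1$. Examples are $\delta_0$ and $r^{-b}k_b$ for $0<b\le d$. We use these elementary facts without comment:

* $k_b\lesssim r^{b-b'}k_{b'}$ for $b'\le b$.
* If $\nu$ is tame and $0<b<d$, then $|\nu|*k_b\lesssim k_b$, and likewise for $\langle x\rangle^{b-d}$. To see this, split the sum at distance $|x|/2$ from $x$.
* $k_1*k_1\lesssim k_2$ and $k_0*k_0\lesssim k_0\log2r$. By Young's inequality, $(r^{-2}k_2)^{*d}\lesssim r^{-d}w$.
* For $b>0$ and $c\ge0$, summing over dyadic $1\le s\le r$,
$$\sum_s s^{-b}(\log2s)^cw_s(x)\lesssim\langle x\rangle^{-b}\log^c(2\langle x\rangle)\,w_r(x).\tag{1.4}$$

## 2. A flow for the self-energy

This section uses only stationarity and ellipticity.

Fix an even smooth function $q\ge0$, compactly supported in the open unit ball, with $q(0)>0$. Let $Q_s$ be convolution with $q_s=q(\cdot/s)/\sum_yq(y/s)$. Put $r_j=2^j$, choose $J$ with $r_J\le\eta^{-1/2}<r_{J+1}$, and define
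$$A_j=\eta+r_j^{-2}Q_{r_j}^2\quad(0\le j\le J),\qquad A_{J+1}=\eta,$$
$$G_j=(A_j+L)^{-1},\qquad\Gamma_j=\nabla G_j\nabla^*.$$
At level $j$ the scale is always $r=r_j$.

Since $\|u-Q_ru\|\lesssim r\|\nabla u\|$, the quadratic form of $A_j+L$ is comparable to $r^{-2}\|u\|^2+\|\nabla u\|^2$. The kernel of $A_j$ has range at most $2r$ and mass $O(r^{-2})$. Hence conjugation by $e^\psi$, where $\psi$ is $(\gamma/r)$-Lipschitz, changes the form by a relative amount $O(\gamma)$. For small $\gamma$ this gives the Combes–Thomas estimate: if $(A_j+L)u=f+\nabla^*h$, then
$$r^{-1}\|e^\psi u\|+\|e^\psi\nabla u\|\lesssim r\|e^\psi f\|+\|e^\psi h\|.\tag{2.1}$$
Because $e^\psi$ commutes with $P^\perp$, the same estimate holds for $A_j+P^\perp LP^\perp$ on mean-zero elements of $\ell^2(\mathbb Z^d;L^2(\Omega))$.

Define, acting on deterministic vector fields,
$$U_j=(A_j+P^\perp LP^\perp)^{-1}P^\perp\nabla^*a,\qquad K_j=\mathbb Ea-\mathbb E[a\nabla U_j].$$
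Then $K_{J+1}=K_\eta$. Each $K_j$ is a self-adjoint convolution operator, so $K_j(-x)=K_j(x)^T$. By (2.1),
$$\|e^\psi K_jf\|\lesssim\|e^\psi f\|.\tag{2.2}$$
In particular $|K_0(x)|\lesssim e^{-\gamma|x|}$.

Checking the mean and the mean-zero part separately gives $(A_j+L)U_j=\nabla^*(a-K_j)$. Hence
$$U_j=G_j\nabla^*(a-K_j),\qquad\mathbb EU_j=0.$$
It follows that $(A_j+L)(1-U_j\nabla)=A_j+\nabla^*K_j\nabla$, and so
$$\bar G_j:=\mathbb EG_j=(A_j+\nabla^*K_j\nabla)^{-1}.\tag{2.3}$$
Subtracting the equations for $U_j$ and $U_{j+1}$ gives
$$U_{j+1}-U_j=G_{j+1}\big[(A_j-A_{j+1})U_j+\nabla^*(K_j-K_{j+1})\big].\tag{2.4}$$
Since $U_j$ and $U_{j+1}$ have mean zero,
$$K_j-K_{j+1}=\mathbb E\big[(a-K_{j+1})\nabla(U_{j+1}-U_j)\big]=\mathbb E\big[U_{j+1}^T(A_j-A_{j+1})U_j\big].\tag{2.5}$$

A *test solution* at level $j$ with centre $o\in\mathbb Z^d$, and its *commutator*, are
$$v_o=s^{d-1}G_jq_s(\cdot-o),\qquad\Xi_o=(a-K_j)\nabla v_o=s^{d-1}U_j^Tq_s(\cdot-o),$$
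where $s\ge1$ and $r/2\le s\le2r$. Then $\mathbb E\Xi_o=0$. By (2.1) and (2.2), almost surely
$$\|\nabla v_o/w(\cdot-o)\|+\|\Xi_o/w(\cdot-o)\|\lesssim r^{d/2}.\tag{2.6}$$

The operator $A_j-A_{j+1}$ is a sum of at most two terms $\pm s^{-2}Q_s^2$, with $s\in\{r_j,r_{j+1}\}$. Let primes denote level $j+1$. Then (2.5) becomes our basic identity:
$$(K_j-K_{j+1})(x)=\sum_s\pm s^{-2d}\sum_o\mathbb E\big[\Xi'_o(x)\otimes\Xi_o(0)\big].\tag{2.7}$$

**Proof of Theorem 2(a).** By stationarity, the inner sum in (2.7) equals $\sum_y\mathbb E[\Xi_0'(x+y)\otimes\Xi_0(y)]$. Cauchy–Schwarz and (2.6) give $|K_j-K_{j+1}|\lesssim r^{-d}w$. By (1.4),
$$|K_j|\lesssim k_0\qquad(0\le j\le J+1).\qquad\square\tag{2.8}$$

## 3. Analytic and probabilistic tools

### 3.1 Nash estimates without a maximum principle

A lattice operator with non-diagonal coefficients need not satisfy a maximum principle. We recover Nash's estimates by compactness.

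**Lemma 3.** *Let $\sigma(t,x)$ be measurable symmetric matrices with $0<\lambda'\le\sigma\le\Lambda'$. Let $p$ be the fundamental solution of $\partial_t+\nabla^*\sigma\nabla$ on $\mathbb Z^d$. There are $\beta\in(0,\frac12]$ and $C$, depending only on $d,\lambda',\Lambda'$, such that for $\tau=(1+t-t')^{1/2}$ and $0\le\kappa\le2$,*
$$|p(t,x;t',y)|\le h(x-y):=C\tau^{-d}e^{C\kappa^2\tau^2-\kappa|x-y|},$$
$$|p(t,x;t',y)-p(t,x';t',y)|\le(|x-x'|/\tau)^\beta\big(h(x-y)+h(x'-y)\big).$$
*The second bound also holds in the variable $y$.*

*Proof.* For a solution $u$, let $\operatorname{osc}(R)$ be its root-mean-square deviation from its mean on $(-R^2,0)\times B_R$. We claim that there are $\theta$ and $R_0$ such that
$$\operatorname{osc}(\theta R)\le\tfrac12\operatorname{osc}(R)\qquad\text{for }R\ge R_0.$$

Suppose this fails for a given $\theta<\frac14$ along a sequence $R_n\to\infty$. Normalize the solutions to have mean zero and $\operatorname{osc}(R_n)=1$, rescale to the unit cylinder, and interpolate. By Caccioppoli's inequality and the Aubin–Lions lemma, a subsequence satisfies
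$$u_n\to u,\qquad\nabla u_n\rightharpoonup\nabla u,\qquad f_n:=\sigma_n\nabla u_n\rightharpoonup f$$
in $L^2$ of the half-size cylinder, and $\partial_tu=\operatorname{div}f$.

Test the equations with $\psi u_n$ and $\psi u$, where $0\le\psi\in C_c^\infty$. This gives $\int\psi f_n\cdot\nabla u_n\to\int\psi f\cdot\nabla u$. By weak lower semicontinuity,
$$f\cdot\nabla u\ge\max(\lambda'|\nabla u|^2,\ |f|^2/\Lambda')\quad\text{a.e.}$$
Thus $f=\hat\sigma\nabla u$ for the symmetric matrix
$$\hat\sigma=\frac{f\otimes f}{f\cdot\nabla u}+I-\frac{\nabla u\otimes\nabla u}{|\nabla u|^2},$$
with $\hat\sigma=I$ where $\nabla u=0$. Its ellipticity constants depend only on $\lambda',\Lambda'$. The continuum Hölder estimate of Nash [N] gives $\operatorname{osc}_u(\theta)\le C\theta^{c}$. For small $\theta$ this is a contradiction, which proves the claim.

Iterating, $\operatorname{osc}(\rho)\lesssim(\rho/R)^\beta\operatorname{osc}(R)$ for $1\le\rho\le R$. At unit scale the equation bounds $\partial_tu$ by differences of neighbouring values. Campanato's argument therefore gives the interior $L^2$–$L^\infty$ and Hölder estimates.

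For $\kappa$-Lipschitz $\psi$, the energy identity gives $\frac d{dt}\|e^\psi u\|^2\le C\kappa^2\|e^\psi u\|^2$. This proves the lemma for bounded $t-t'$. Otherwise, combine it with the $L^2$–$L^\infty$ estimate on a cylinder of radius $c\tau$ to get
$$\sum_y|p(t,x;t',y)|^2e^{2\kappa|x-y|}\lesssim\tau^{-d}e^{C\kappa^2\tau^2}.$$
By time reversal the same holds for the sum over $x$. The semigroup property now gives the first bound, and the Hölder estimate gives the second. $\square$

### 3.2 The massless field

Write $\partial_z=\partial/\partial\phi(z)$ and $\dot a(z)=\tilde a'(\phi(z))$. Call $F$ *admissible* if it is a bounded pointwise limit of local $C^1$ functions $F_n$ such that $\partial_zF_n\to\partial_zF$ pointwise and $\sum_z\sup_{n,\phi}|\partial_zF_n|<\infty$.

For each of our resolvents $G$,
$$\partial_zG(x,y)=-\nabla G(z,x)\cdot\dot a(z)\nabla G(z,y).\tag{3.1}$$
All functionals used below are admissible: replace $a$ by $I$ outside a large box and use (2.1). The inequalities (3.2)–(3.4) pass to weak limits for local functions, and then to admissible functions by dominated convergence. So it suffices to check them on the torus with $m>0$, up to errors that vanish in the limit.

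The Brascamp–Lieb inequality [BL], $\operatorname{Var}F\le\mathbb E[\partial F\cdot(H'')^{-1}\partial F]$, gives
$$\operatorname{Var}F\lesssim\mathbb E\sum_{z,z'}\langle z-z'\rangle^{2-d}|\partial_zF||\partial_{z'}F|.\tag{3.2}$$
Integration by parts gives $\mathbb E[h\cdot\partial F]=\operatorname{Cov}(F,h\cdot\partial H)$ and $\operatorname{Var}(h\cdot\partial H)=\mathbb E[h\cdot H''h]$. Hence, for finitely supported $h$,
$$\Big|\sum_zh(z)\,\mathbb E\partial_zF\Big|^2\lesssim\|\nabla h\|^2\operatorname{Var}F.\tag{3.3}$$

The next lemma uses cancellation in $\sum_z\partial_zF$ to avoid a logarithmic loss. At scale $r$ put
$$[F]_x=\Big\|\sum_z\partial_zF\Big\|_2+\sup_z\frac{\|\partial_zF\|_2}{k_0(z-x)},\qquad\omega(x)=\langle x\rangle^{2-d}+r\langle x\rangle^{1-d}.$$

**Lemma 4.** *Under (M), admissible $F,F'$ satisfy $|\operatorname{Cov}(F,F')|\lesssim[F]_x[F']_y\,\omega(x-y)$.*

*Proof.* Take $\beta$ from Lemma 3, applied with the bounds on $V''$. Put
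$$\nu(z)=(|z-x|/r)^\beta|\partial_zF|\quad(z\ne x),\qquad\nu(x)=\Big|\sum_z\partial_zF\Big|+\sum_{z\ne x}\nu(z).$$
Define $\nu'$ in the same way from $F'$ and $y$. Then $\|\nu(x+\cdot)\|_2\lesssim[F]_x(\delta_0+r^{-\beta}k_\beta)$, and the kernel in parentheses is tame. It therefore suffices to prove
$$|\operatorname{Cov}(F,F')|\lesssim\sum_{z,z'}\|\nu(z)\|_2\|\nu'(z')\|_2\,\omega(z-z').\tag{3.4}$$

Let $\phi_t$ be the stationary Langevin dynamics on the torus, and let $p$ be the kernel of Lemma 3 for $\sigma=V''(\nabla\phi_t)$. The Helffer–Sjöstrand formula [HS, NS] reads
$$\operatorname{Cov}(F,F')=\int_0^\infty e^{-m^2t}\,\mathbb E\sum_{z,z'}\partial_zF(\phi_0)\,\partial_{z'}F'(\phi_t)\sum_{n\in\mathbb Z^d}p(t,z'+Nn;0,z)\,dt.$$
By Lemma 3 with $\kappa=cm$, the terms with $n\ne0$ vanish as $N\to\infty$.

In the remaining term, split $p$ at time $t/2$. Put $\tau=(1+t/2)^{1/2}$ and $h_\tau=\tau^{-d}e^{-|\cdot|/\tau}$. Adding and subtracting $p(t/2,u;0,x)$, and using Lemma 3 with $\kappa=1/\tau$, gives
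$$\Big|\sum_zp(t/2,u;0,z)\,\partial_zF\Big|\lesssim(1+r/\tau)^\beta\sum_z\nu(z)h_\tau(u-z).$$
The other half satisfies the same bound with $\nu'$. Sum over $u$ and apply Cauchy–Schwarz in $\Omega$. Since $2\beta\le1$ and $\int_0^\infty(1+r/\tau)\,h_\tau*h_\tau\,dt\lesssim\omega$, this proves (3.4). $\square$

### 3.3 Resampling and concentration

Under (I), let $F^z$ be $F$ with $a(z)$ replaced by an independent copy $\hat a(z)$. Put $\Delta_zF=F^z-F$ and $b_z=\hat a(z)-a(z)$. Write $\Gamma=\nabla G\nabla^*$. Two applications of the resolvent identity give
$$b_z\nabla G^z(z,y)=t_z\nabla G(z,y),\qquad\Delta_zG(x,y)=-\nabla G(z,x)\cdot t_z\nabla G(z,y),\tag{3.5}$$
where $t_z=b_z-b_z\Gamma^z(z,z)b_z$ is bounded.

Let $\hat{\mathbb E}$ integrate over the copies. The moment form of the Efron–Stein inequality [BBLM] states that for $p\ge2$,
$$\|F-\mathbb EF\|_p\lesssim\Big\|\Big(\sum_z\hat{\mathbb E}|\Delta_zF|^2\Big)^{1/2}\Big\|_p.\tag{3.6}$$

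Let $p_*=2d/(d+2)\in(1,2)$. Suppose that $(\partial_zF)_z$ under (M), or $(\Delta_zF)_z$ under (I), has $\ell^{p_*}$ norm at most a constant $b$, almost surely. Then
$$\|F-\mathbb EF\|_p\lesssim b\qquad\text{for all }p<\infty.\tag{3.7}$$
Under (I) this follows from (3.6). Under (M), (3.2) and the Hardy–Littlewood–Sobolev inequality give $\operatorname{Var}F\lesssim\mathbb E\|\partial F\|_{\ell^{p_*}}^2$. Apply this inductively to the powers of $F-\mathbb EF$.

## 4. Gradient bounds

**Proposition 5.** *Under (M) or (I) there is a stationary field $X\ge1$, with $\|X(0)\|_p\lesssim1$ for all $p<\infty$, such that*
$$|G_j(x,y)|\lesssim k_2(x-y),\qquad|\nabla G_j(x,y)|\lesssim X(x)k_1(x-y),$$
$$|\Gamma_j(x,y)|\lesssim X(x)X(y)k_0(x-y).$$
*In particular $|\nabla v_o(x)|\lesssim X(x)w(x-o)$. The bound on $G_j$ holds for every elliptic coefficient field.*

*Proof.* Steps 1–3 treat $G=(r^{-2}+L)^{-1}$ for any $r\ge1$.

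**Step 1: concentration.** Integrate Lemma 3 against $e^{-t/r^2}$, with $\kappa=1/\tau+c/r$. This gives
$$|G(x,y)|\lesssim k_2(x-y),\qquad|\nabla G(x,y)|\lesssim\langle x-y\rangle^{2-d-\beta}.$$
Put $R=\langle x-y\rangle$. Caccioppoli's inequality on dyadic annuli gives
$$\sum_x\frac{|\nabla G(x,y)|}{w(x-y)}\lesssim r,\qquad\sum_z|\nabla G(z,x)||\nabla G(z,y)|\lesssim R^{2-d}\log2R.\tag{4.1}$$
For the second bound, an annulus of radius $\rho\le R/8$ about $x$ or $y$ contributes $\lesssim\rho^{1-d/2}\cdot\rho^{d/2-1}R^{2-d}$. The remaining region contributes $O(R^{2-d})$.

Each summand in the second sum is $O(R^{2-d-\beta})$. Interpolating, its $\ell^{p_*}$ norm is $O(R^{2-d-2\delta})$ for some $\delta\in(0,1)$. Apply (3.7), using (3.1) or (3.5), and take the geometric mean with $|G|\lesssim k_2$. We obtain
$$\|G(x,y)-\mathbb EG(x,y)\|_p\lesssim k_{2-\delta}(x-y).\tag{4.2}$$

**Step 2: a Lipschitz estimate.** Fix $\gamma_0$ much smaller than the rate $\gamma$ in Step 1, and put $N_s(u)=\sup_xe^{-\gamma_0|x|/s}|u(x)|$. We construct $X(0)$ such that, for all $u$ and all $R\ge1$,
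$$|\nabla u(0)|\le X(0)\big(R^{-1}N_R(u)+R\,N_R(Lu)\big).\tag{4.3}$$

For $s\ge1$ let $T=T_s=(1+s^2L)^{-1}$ and $\bar T=\mathbb ET$. Both are bounded for $N_s$ and $N_{s/2}$, and both fix constants. The kernel of $\bar T$ is even, so $\bar T$ fixes affine functions. Since $\bar T$ is a convolution, $\nabla_i\nabla_l\bar T^2=(\nabla_i\bar T)(\nabla_l\bar T)$. By (4.1),
$$N_s(\nabla^2\bar T^2u)\lesssim s^{-2}N_s(u).\tag{4.4}$$
Put
$$\epsilon_s=\sup_xe^{-\gamma_0|x|/s}\sum_y|T-\bar T|(x,y)\,e^{\gamma_0|x-y|/s}.$$
Then $\epsilon_s\lesssim1$ and $N_{s/2}((T^2-\bar T^2)u)\lesssim\epsilon_sN_s(u)$. Bounding the supremum by an $\ell^p$ sum and using (4.2) gives $\|\epsilon_s\|_p\lesssim s^{d/p-\delta}$.

Let $\ell_s$ be an affine function minimizing $\mathcal E_s=s^{-1}N_s(u-\ell_s)$. For $s\le R$, write
$$u=\ell_s+\bar T^2(u-\ell_s)+(T^2-\bar T^2)(u-\ell_s(0))+s^2(T+T^2)Lu.$$
Subtract from the second term its first-order Taylor polynomial at $0$, and use (4.4). For $\theta\le\frac12$ and $\theta s\ge1$ this gives
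$$\mathcal E_{\theta s}\le C\theta\,\mathcal E_s+C\theta^{-1}\big[\epsilon_s(\mathcal E_s+|\nabla\ell_s|)+sN_R(Lu)\big].$$
Fix $\theta$ with $C\theta\le\frac12$. By minimality, $|\nabla\ell_{\theta s}-\nabla\ell_s|\le C_1\mathcal E_s$. So $\Phi_s=|\nabla\ell_s|+2C_1\mathcal E_s$ satisfies
$$\Phi_{\theta s}\le(1+C\epsilon_s)\Phi_s+CsN_R(Lu).$$
Iterate over the scales $s=\theta^{-i}\le R$. At the largest one $\Phi_s\lesssim R^{-1}N_R(u)$, and $|\nabla u(0)|\lesssim\Phi_1$. This proves (4.3) with
$$X(0)=C\prod_{i\ge1}(1+C\epsilon_{\theta^{-i}}).$$
Let $i_*$ be the last $i$ with $\epsilon_{\theta^{-i}}>\theta^{i\delta/2}$, or $0$ if there is none. Then $X(0)\le C^{1+i_*}$. By Markov's inequality the tail of $i_*$ decays faster than any exponential, so $X(0)$ has all moments. Define $X(x)$ by translation.

**Step 3: gradients of $G$.** Let $n=d+1$. For $s\ge1$ the kernels of $T_s^{n-1}$ and $T_s^n$ are $O(s^{-d}w_s)$. Also $LT_s^n=s^{-2}(T_s^{n-1}-T_s^n)$. So (4.3) gives $|\nabla T_s^n(x,y)|\lesssim X(x)s^{-d-1}w_s(x-y)$, and hence
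$$|\nabla T_s^{2n}(x,y)|\lesssim X(x)s^{-d-1}w_s(x-y),$$
$$|\nabla T_s^{2n}\nabla^*(x,y)|\lesssim X(x)X(y)s^{-d-2}w_s(x-y).$$
For $s\le1$ these kernels are $O(e^{-\gamma|x-y|})$, by the Combes–Thomas argument. The spectral theorem gives
$$G=2(2n-1)\int_0^r(1-s^2/r^2)^{2n-2}\,T_s^{2n}\,s\,ds.$$
Integrating the bounds above proves the proposition for $G$.

**Step 4: the regulator.** Put $S=r^{-2}-A_j$, so that $|S|\lesssim r^{-2}(\delta_0+r^{-d}w)$. The resolvent identity gives
$$G_j=\sum_{i<2d}(GS)^iG+(GS)^dG_j(SG)^d.$$
Since $|GS|\lesssim r^{-2}k_2$, the sum is $O(k_2)$ and $|(GS)^d|\lesssim r^{-d}w$. By (2.1) the last term is $O(r^{2-d}w)$. Hence $|G_j|\lesssim k_2$. The gradient bounds now follow from
$$\nabla G_j=\nabla G(1+SG_j),\qquad\Gamma_j=\nabla G\nabla^*+\nabla G(S+SG_jS)G\nabla^*.\qquad\square$$

## 5. The self-energy in the massless environment

Assume (M). Let $F_o$ be $\nabla v_o$ or $a\nabla v_o$ at level $j$, and let $F'_o$ be one of these at level $j+1$. We claim that
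$$\mathcal C(x):=r^{-2d}\sum_o\operatorname{Cov}(F'_o(x),F_o(0))\qquad\text{satisfies}\qquad|\mathcal C|\lesssim r^{1-d}k_1.\tag{5.1}$$

Take the centre $o=0$. By (3.1),
$$\partial_z\nabla v(y)=-\Gamma_j(y,z)\dot a(z)\nabla v(z).$$
Proposition 5 gives $\|\partial_z\nabla v(y)\|_2\lesssim k_0(y-z)w(y)$. The sum $\sum_z\partial_z\nabla v=-\Gamma_j(\dot a\nabla v)$ is controlled in weighted $\ell^2$ by (2.1) and (2.6). For $a\nabla v$ there is one extra term, $\delta_{yz}\dot a(y)\nabla v(y)$, which satisfies the same bounds. Thus
$$\sum_y[F_0(y)]_y^2\,w(y)^{-2}\lesssim r^d,$$
and likewise for $F'$. By stationarity, Lemma 4 and Cauchy–Schwarz,
$$|\mathcal C(x)|\lesssim r^{-2d}\omega(x)\sum_y[F'_0(x+y)]_{x+y}[F_0(y)]_y\lesssim r^{-d}\omega(x)w(x).$$
This proves (5.1).

**Proof of Theorem 2(b).** Insert $\Xi=a\nabla v-K\nabla v$ into (2.7). Then $K_j-K_{j+1}$ is a bounded linear combination of kernels $Y'*\mathcal C*Y$, where $Y'\in\{\delta_0,K_{j+1}\}$ and $Y\in\{\delta_0,K_j\}$.

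Since $2(d-1)>d$, (5.1) gives $\|\mathcal C/w\|\lesssim r^{1-d}$. By (2.2), the same bound holds for $K_j-K_{j+1}$. Cauchy–Schwarz then gives
$$\sum_x|K_j-K_{j+1}|(x)/w(x)\lesssim r^{1-d/2}.$$
This is summable over dyadic $r$. Together with (2.8), it shows that every $K_j$ is tame, uniformly in $j$ and $\eta$.

Convolution with $Y$ and $Y'$ therefore preserves the pointwise bound (5.1). Using (1.4) to sum the increments,
$$|K_j-K_{j+1}|\lesssim r^{1-d}k_1,\qquad|K_j(x)|\lesssim\langle x\rangle^{2-2d}w(x).\tag{5.2}$$
The case $j=J+1$ is the assertion. $\square$

## 6. Proof of Theorem 1

We repeatedly use the bound $\sum_x\langle x\rangle^{4-2d}w(x)\lesssim\mu(r)$.

### 6.1 The zero mode

Fix a unit vector $e$. Let $r=\eta^{-1/2}$, $\ell(x)=e\cdot x$ and $\chi_\eta=-G_\eta\nabla^*(ae)$. The field $\chi_\eta$ is stationary with mean zero, and $|\chi_\eta|\lesssim r$ by (4.1). Since $L(\ell+\chi_\eta)=-\eta\chi_\eta$, (4.3) gives $|e+\nabla\chi_\eta|\lesssim X$. Moreover
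$$\partial_z\chi_\eta(0)=-\nabla G_\eta(z,0)\cdot\dot a(z)(e+\nabla\chi_\eta(z)),\tag{6.1}$$
so $\|\partial_z\chi_\eta(0)\|_2\lesssim k_1(z)$. By (3.2),
$$\mathbb E\chi_\eta^2\lesssim\sum_z\langle z\rangle^{2-d}(k_1*k_1)(z)\lesssim\mu(r).\tag{6.2}$$

Let $\bar a_\eta=\sum_xK_\eta(x)$. Applying $U_{J+1}$ to the constant field $e$ gives $-\chi_\eta$, so $\bar a_\eta e=\mathbb E[a(e+\nabla\chi_\eta)]$. Therefore
$$e\cdot\bar a_\eta e=\min_\chi\mathbb E\big[\eta\chi^2+(e+\nabla\chi)\cdot a(e+\nabla\chi)\big],\tag{6.3}$$
with minimizer $\chi_\eta$. In particular $\bar a_\eta\downarrow a_{\rm hom}$ as $\eta\downarrow0$.

Testing (6.3) with $\chi_{\eta/4}$ gives $0\le e\cdot(\bar a_\eta-\bar a_{\eta/4})e\le\eta\,\mathbb E\chi_{\eta/4}^2$. Summing over $\eta,\eta/4,\dots$ yields $|\bar a_\eta-a_{\rm hom}|\lesssim\eta\,\mu(\eta^{-1/2})$. By (5.2), $\sum_x|K_i-K_{i+1}|\lesssim r_i^{2-d}$. Hence for all $j$,
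$$\Big|\sum_xK_j(x)-a_{\rm hom}\Big|\lesssim r_j^{-2}\mu(r_j).\tag{6.4}$$

### 6.2 Proof of (a)

Let $r=r_j$ and $\zeta=\xi+i\kappa$, with $\xi\in[-\pi,\pi]^d$ and $|\kappa|\le\gamma/r$. Let $\mathsf d(\zeta)=(e^{i\zeta_l}-1)_l$ be the symbol of $\nabla$. By (5.2),
$$\hat K_j(\zeta)=\hat K_j(0)-iZ(\zeta)+O(|\zeta|^2\mu(r)),$$
where
$$Z(\zeta)=\sum_xK_j(x)\sin(\zeta\cdot x)=O(|\zeta|\mu(r)).$$
The matrix $Z$ is antisymmetric, and $\mathsf d(-\zeta)=-\mathsf d(\zeta)+O(|\zeta|^2)$. Together with (6.4) this gives
$$|\mathsf d(-\zeta)\cdot(\hat K_j(\zeta)-a_{\rm hom})\mathsf d(\zeta)|\lesssim r^{-4}\mu(r)(1+r|\xi|)^4.$$

Put $g_j=(A_j+\nabla^*a_{\rm hom}\nabla)^{-1}$. By Proposition 5, the symbols of $\bar G_j$ and $g_j$ at $\zeta$ are $O(r^2)$. By (2.3), the symbol of $\bar G_j-g_j$ is therefore $O(\mu(r)(1+r|\xi|)^4)$.

The resolvent identity gives $(\bar G_{j+1}-g_{j+1})-(\bar G_j-g_j)=M_j+R_j$, where
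$$M_j=(\bar G_{j+1}\bar G_j-g_{j+1}g_j)(A_j-A_{j+1}),$$
$$R_j=\mathbb E\big[(G_{j+1}-\bar G_{j+1})(A_j-A_{j+1})(G_j-\bar G_j)\big].$$
Because $q$ is smooth, the symbol of $A_j-A_{j+1}$ is $O(r^{-2}(1+r|\xi|)^{-N})$ for every $N$. Hence $|\hat M_j(\zeta)|\lesssim\mu(r)(1+r|\xi|)^{-N}$ for every $N$. Fourier inversion on the shifted contour gives
$$|\nabla^nM_j|\lesssim\mu(r)\,r^{-d-n}w.$$
The kernel of $\nabla R_j\nabla^*$ is a bounded combination of the kernels $\mathcal C$ in (5.1), with $F=\nabla v$ and $F'=\nabla v'$. So $|\nabla^nR_j|\lesssim r^{1-d}k_1$ for $n\ge2$.

At level $0$, $\bar G_0-g_0$ decays exponentially. Summing over $j$ with (1.4), we get for $n\ge2$
$$|\nabla^n(\bar G_\eta-g_\eta)(x)|\lesssim\big(\mu(\langle x\rangle)\langle x\rangle^{-d-n}+\langle x\rangle^{2-2d}\big)e^{-\gamma\sqrt\eta|x|}.$$
For $n=2$ the first term dominates. The cases $n=1$ and $n=0$ follow by summing to infinity along a coordinate ray on which $|x|$ increases.

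It remains to compare $g_\eta$ with $G_{{\rm hom},\eta}$. The symbol of $\nabla^*a_{\rm hom}\nabla$ is even, so it equals $\zeta\cdot a_{\rm hom}\zeta+O(|\zeta|^4)$. Its real part is at least $c|\xi|^2-C|\kappa|^2$.

For $t\ge1$, shift contours by $|\kappa|=t^{-1/2}+\gamma\sqrt\eta$. This shows that the $n$-th lattice differences of the lattice and continuum heat kernels differ by at most
$$Ct^{-(d+n+2)/2}\,e^{\eta t-|x|/\sqrt t-\gamma\sqrt\eta|x|}.$$
For $t\le1$ both kernels are $O(e^{-|x|})$ at nonzero lattice points. Integrating against $e^{-\eta t}$ gives
$$|\nabla^n(g_\eta-G_{{\rm hom},\eta})(x)|\lesssim\langle x\rangle^{-d-n}e^{-\gamma\sqrt\eta|x|}\qquad(|x|>n).\qquad\square$$

### 6.3 Proof of (c)

Here $r\simeq1/\varepsilon$, and constants may depend on $f$ and $\eta$. Proposition 5 gives $|\nabla u_\varepsilon|\lesssim\varepsilon X$, so $\|\partial_zu_\varepsilon(x)\|_2\lesssim\varepsilon k_1(x-z)$. As in (6.2), $\operatorname{Var}u_\varepsilon(x)\lesssim\varepsilon^2\mu(r)$.

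By (1.3), $\bar G_{\varepsilon^2\eta}-g_{\varepsilon^2\eta}$ has $\ell^1$ norm $O(r)$. By Taylor's formula,
$$(\varepsilon^2\eta+\nabla^*a_{\rm hom}\nabla)\,u_{\rm hom}(\varepsilon\,\cdot)=\varepsilon^2f(\varepsilon\,\cdot)+O(\varepsilon^3),$$
and $g_{\varepsilon^2\eta}$ has $\ell^1$ norm $O(r^2)$. Thus $|\mathbb Eu_\varepsilon(x)-u_{\rm hom}(\varepsilon x)|\lesssim\varepsilon$. $\square$

### 6.4 Proof of (b)

Use the notation of §6.1. Since $G_\eta\ell=\eta^{-1}(\ell+\chi_\eta)$, stationarity and (6.1) give
$$\sum_z\ell(z)\,\mathbb E\partial_z\chi_\eta(0)=\eta^{-1}\,\mathbb E\big[(e+\nabla\chi_\eta)\cdot\dot a\,(e+\nabla\chi_\eta)\big].$$
The last expectation lies between two positive constants independent of $\eta$. Indeed $\mathbb E|e+\nabla\chi_\eta|^2\ge1$, the fourth moment is bounded, and $\tilde a'$ is uniformly positive on compact sets.

Fix $M$ large. For $M\eta\le1$, the variable $F=\chi_\eta(0)-\chi_{M\eta}(0)$ then satisfies
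$$\sum_z\ell(z)\,\mathbb E\partial_zF\gtrsim r^2.$$
Since $|\mathbb E\partial_zF|\lesssim k_1(z)$, this remains true when $\ell$ is cut off smoothly at a large multiple of $r$. The cut-off function $h$ has $\|\nabla h\|^2\lesssim r^d$. By (3.3), $\mathbb EF^2\gtrsim r^{4-d}$.

On stationary fields, $L$ is a nonnegative self-adjoint operator. The fields $\chi_{M^i\eta}$ and $\chi_{M^i\eta}-\chi_{M^{i+1}\eta}$ are nonnegative functions of this operator applied to the same vector $-\nabla^*(ae)$. Their inner products are therefore nonnegative. For small $\eta$ we conclude that
$$\mathbb E\chi_\eta^2\gtrsim\sum_{i\ge0:\ M^{i+1}\eta\le1}(M^{-i/2}r)^{4-d}\gtrsim\mu(r).$$
By (6.3), $e\cdot(\bar a_\eta-a_{\rm hom})e\ge\eta\,\mathbb E\chi_\eta^2$. Differentiating the symbols twice at $\xi=0$ gives
$$\sum_x(e\cdot x)^2(\bar G_\eta-g_\eta)(x)=2\eta^{-2}\,e\cdot(\bar a_\eta-a_{\rm hom})e\gtrsim r^2\mu(r).$$
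If (1.3) held for $n=0$ with $o(\mu)$ in place of $\mu$, the left side would be $o(r^2\mu(r))$, a contradiction. An improvement for $n=1$ or $n=2$ would imply one for $n=0$, by summation along rays. $\square$

## 7. Independent coefficients: proof of Theorem 2(c)

Assume (I). Put $k=k_0$, and write $F\prec f$ if $\|F\|_p\lesssim(\log2r)^Cf$ for every $p<\infty$. Thus $k*k\prec k$. By (2.7) and (1.4), it suffices to prove
$$\mathbb E\big[\Xi'_o(x)\otimes\Xi_o(y)\big]\prec\langle x-y\rangle^{-2d}\,w(x-o)\,w(y-o).\tag{7.1}$$

Let $\mathbb E_B$ integrate out the coefficients in $B\subset\mathbb Z^d$, and let $\operatorname{Cov}_B$ be the corresponding conditional covariance. Put $D_z=1-\mathbb E_{\{z\}}=-\hat{\mathbb E}\Delta_z$. Enumerating $B=\{z_1,z_2,\dots\}$ gives the orthogonal decomposition
$$1-\mathbb E_B=\sum_i\mathbb E_{\{z_1,\dots,z_{i-1}\}}D_{z_i}.$$
It follows that, for any $B$ and any $B'$ disjoint from $B$,
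$$\|\operatorname{Cov}_B(F,F')\|_p\le\sum_{z\in B}\|D_zF\|_{2p}\|D_zF'\|_{2p},\tag{7.2}$$
$$\big|\mathbb E[F(1-\mathbb E_B)(1-\mathbb E_{B'})F']\big|\le\sum_{z\in B,\,z'\in B'}\|D_zD_{z'}F\|_2\|D_zD_{z'}F'\|_2.\tag{7.3}$$

### 7.1 Sensitivity

Let $W_j=I-(a-K_j)\Gamma_j=I-U_j^T\nabla^*$. By Proposition 5 and (2.8),
$$\Gamma(x,z),\ W(x,z)\prec k(x-z),\qquad\nabla v(x),\ \Xi(x)\prec w(x-o).$$
Here and below we drop the level and the centre when they are fixed. From (3.5),
$$\Delta_z\nabla v(x)=-\Gamma(x,z)t_z\nabla v(z),\qquad\Delta_z\Gamma(x,y)=-\Gamma(x,z)t_z\Gamma(z,y),$$
$$\Delta_z\Xi(x)=W(x,z)t_z\nabla v(z),\qquad\Delta_zW(x,y)=-W(x,z)t_z\Gamma(z,y).$$
Resampling preserves the law of the field. For $y\ne z$ we therefore have $\Delta_yt_z=-b_z\Delta_y\Gamma^z(z,z)b_z\prec k(y-z)^2$.

Put $Y_z=t_z\nabla v(z)$. Collecting these bounds,
$$D_z\nabla v(x),\ D_z\Xi(x)\prec k(x-z)w(x-o),\tag{7.4}$$
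$$\Delta_yW(x,z)\prec k(x-y)k(y-z),\qquad\Delta_yY_z\prec k(y-z)w(z-o)\quad(y\ne z).\tag{7.5}$$
Using (7.2) with $B=\mathbb Z^d$ and (7.4) in (2.7) gives the preliminary bound
$$K_j-K_{j+1}\prec r^{-d}k.\tag{7.6}$$

### 7.2 Averaging near the base point

**Lemma 6.** *If $B$ is the ball of radius $\rho>0$ about $x$, then for all $z$,*
$$D_z\mathbb E_B\Xi(x)\prec\rho^{-d}k(x-z)w(x-o).$$

*Proof.* For $0\le\theta\le d$ consider the following statements, each for all levels, test solutions, $x$ and $\rho$:

* $(\mathrm I_\theta)$: $\ \mathbb E_B\Xi(x)\prec\rho^{-\theta}w(x-o)$.
* $(\mathrm{II}_\theta)$: $\ \mathbb E_BW(x,z)\prec\rho^{-\theta}k(x-z)$ for $z\notin B$.
* $(\mathrm{III}_\theta)$: $\ D_z\mathbb E_B\Xi(x)\prec\rho^{-\theta}k(x-z)w(x-o)$.

We know $(\mathrm I_0)$. We prove $(\mathrm I_\theta)\Rightarrow(\mathrm{II}_\theta)\Rightarrow(\mathrm{III}_\theta)\Rightarrow(\mathrm I_{\theta+d/2})$. Taking $\theta=0,\,d/2,\,d$ in turn then gives $(\mathrm{III}_d)$, which is the lemma.

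*$(\mathrm I_\theta)\Rightarrow(\mathrm{II}_\theta)$.* Transposing (2.4) gives
$$(W_i-W_{i+1})(x,z)=\sum_s\pm s^{-2d}\sum_o\Xi_o(x)\otimes\nabla v'_o(z)+\big((K_i-K_{i+1})\Gamma_{i+1}\big)(x,z).$$
Work at scale $r_i$. By (7.6), the last term is $\prec r_i^{-d}k(x-z)$. In the first term, write the conditional expectation as the product of the conditional expectations plus the conditional covariance. By $(\mathrm I_\theta)$, (7.2) and (7.4),
$$\mathbb E_B[\Xi_o(x)\otimes\nabla v_o'(z)]\prec\big(\rho^{-\theta}+k(x-z)\big)w(x-o)w(z-o).$$
For $z\notin B$ we have $\langle x-z\rangle^{-d}\le\rho^{-\theta}$. Summing over $o$,
$$\mathbb E_B(W_i-W_{i+1})(x,z)\prec\rho^{-\theta}r_i^{-d}w_{r_i}(x-z).$$
Now sum over $i<j$ using (1.4), and note that $W_0(x,z)\prec e^{-\gamma|x-z|}$.

*$(\mathrm{II}_\theta)\Rightarrow(\mathrm{III}_\theta)$.* The left side of $(\mathrm{III}_\theta)$ vanishes for $z\in B$. Let $z\notin B$, and let $B_1$ be the ball of radius $\rho/2$ about $x$. Then
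$$D_z\mathbb E_B\Xi(x)=-\hat{\mathbb E}\,\mathbb E_B\Big[\mathbb E_{B_1}W(x,z)\,\mathbb E_{B_1}Y_z+\operatorname{Cov}_{B_1}(W(x,z),Y_z)\Big].$$
The first term is controlled by $(\mathrm{II}_\theta)$. For $y\in B_1$ we have $|y-z|\ge|x-z|/2$. So by (7.2) and (7.5), the second term is
$$\prec\sum_{y\in B_1}k(x-y)k(y-z)^2w(z-o)\prec k(x-z)^2w(z-o)\prec\rho^{-\theta}k(x-z)w(x-o).$$

*$(\mathrm{III}_\theta)\Rightarrow(\mathrm I_{\theta+d/2})$.* We have $\mathbb E\Xi=0$ and $\|\Delta_zF\|_p\le2\|D_zF\|_p$. By (3.6) and Minkowski's inequality, for $p\ge2$,
$$\|\mathbb E_B\Xi(x)\|_p^2\lesssim\sum_{z\notin B}\|D_z\mathbb E_B\Xi(x)\|_p^2.$$
Finally, $\sum_{|z|>\rho}\langle z\rangle^{-2d}\lesssim\rho^{-d}$. $\square$

### 7.3 Proof of (7.1)

Let $F$ be a component of $\Xi'_o(x)$ and $F'$ a component of $\Xi_o(y)$. Both have mean zero. We may assume that $\rho=|x-y|/4\ge1$. Let $B$ and $B'$ be the balls of radius $\rho$ about $x$ and $y$. Then
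$$\mathbb E[FF']=\operatorname{Cov}(\mathbb E_BF,F')+\operatorname{Cov}\big((1-\mathbb E_B)F,\mathbb E_{B'}F'\big)+\mathbb E[F(1-\mathbb E_B)(1-\mathbb E_{B'})F'].$$
By (7.2), (7.4) and Lemma 6, the first two terms are
$$\prec\rho^{-d}(k*k)(x-y)\,w(x-o)w(y-o)\prec\rho^{-2d}w(x-o)w(y-o).$$

For the third term take $z\in B$ and $z'\in B'$. Then $|z-z'|\ge2\rho$ and $|x-z'|\ge|x-z|$. Apply (7.5) to $\Delta_z\Xi'(x)=W(x,z)Y_z$ at level $j+1$, and argue symmetrically for $F'$. This gives
$$D_zD_{z'}F\prec\rho^{-d}k(x-z)w(x-o),\qquad D_zD_{z'}F'\prec\rho^{-d}k(y-z')w(y-o).$$
Since $\sum k\prec1$, (7.3) shows that the third term is also $\prec\rho^{-2d}w(x-o)w(y-o)$. This proves (7.1).

Inserting (7.1) into (2.7) gives
$$|K_j-K_{j+1}|(x)\lesssim(\log2r)^C\,r^{-d}\langle x\rangle^{-2d}w(x).$$
Summing over $j$ with (1.4) proves Theorem 2(c). $\square$

## References

* [AL] M. Avellaneda, F.-H. Lin, *Compactness methods in the theory of homogenization*, Comm. Pure Appl. Math. 40 (1987).
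* [AS] S. Armstrong, C. Smart, *Quantitative stochastic homogenization of convex integral functionals*, Ann. Sci. Éc. Norm. Supér. 49 (2016).
* [B] J. Bourgain, *On a homogenization problem*, J. Stat. Phys. 172 (2018).
* [BBLM] S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, *Moment inequalities for functions of independent random variables*, Ann. Probab. 33 (2005).
* [BGO] P. Bella, A. Giunti, F. Otto, *Quantitative stochastic homogenization: local control of homogenization error through corrector*, arXiv:1504.02487.
* [BL] H. Brascamp, E. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).
* [CD] J. Conlon, M. Dabkowski, *On regularity of averaged Green's functions in homogenization of elliptic PDE*, arXiv:2610.01656.
* [CF] J. Conlon, A. Fahim, *Strong convergence to the homogenized limit of elliptic equations with random coefficients II*, arXiv:1207.6077.
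* [CN] J. Conlon, A. Naddaf, *Green's functions for elliptic and parabolic equations with random coefficients*, New York J. Math. 6 (2000).
* [CS] J. Conlon, T. Spencer, *Strong convergence to the homogenized limit of elliptic equations with random coefficients*, arXiv:1101.4914.
* [D] M. Duerinckx, *Non-perturbative approach to the Bourgain–Spencer conjecture in stochastic homogenization*, arXiv:2102.06319.
* [DGL] M. Duerinckx, A. Gloria, M. Lemm, *A remark on a surprising result by Bourgain in homogenization*, Comm. Partial Differential Equations 44 (2019).
* [DGO] M. Duerinckx, A. Gloria, F. Otto, *The structure of fluctuations in stochastic homogenization*, Comm. Math. Phys. 377 (2020).
* [DLP] M. Duerinckx, M. Lemm, F. Pagano, *On Bourgain's approach to stochastic homogenization*, arXiv:2406.09909.
* [GNO] A. Gloria, S. Neukamm, F. Otto, *Quantitative estimates in stochastic homogenization for correlated coefficient fields*, arXiv:1910.05530.
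* [HS] B. Helffer, J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994).
* [KeL] M. Keller, M. Lemm, *Asymptotic expansion of the annealed Green's function and its derivatives*, arXiv:2107.11583.
* [KiL] J. Kim, M. Lemm, *On the averaged Green's function of an elliptic equation with random coefficients*, arXiv:1804.10260.
* [MO] D. Marahrens, F. Otto, *Annealed estimates on the Green function*, arXiv:1304.4408.
* [N] J. Nash, *Continuity of solutions of parabolic and elliptic equations*, Amer. J. Math. 80 (1958).
* [NS] A. Naddaf, T. Spencer, *On homogenization and scaling limit of some gradient perturbations of a massless free field*, Comm. Math. Phys. 183 (1997).
* [W] C. Wetterich, *Exact evolution equation for the effective potential*, Phys. Lett. B 301 (1993).
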